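\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\tth}{\mathtt{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Real}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
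\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Benjamin--Feir spectrum of standing, short-crested\\ and quasi-periodic water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Benjamin--Feir instability of gravity water waves that are not Stokes waves. We consider the irrotational Euler equations in two or three dimensions, in finite or infinite depth, and any sufficiently smooth solution that stays close to a non-resonant superposition of finitely many plane waves of small amplitude $\e$. This class contains standing, short-crested and time quasi-periodic waves. For long-wave Floquet exponents outside finitely many directions, we conjugate the linearized equations, up to $o(\e^2)$, to the direct sum of one $2\times2$ Benjamin--Feir block for each plane wave and a norm-preserving block. This gives all growth rates of order $\e^2$ in closed form. The waves are unstable in the plane above Whitham's critical depth, and in space at all depths outside a discrete set. Standing waves are unstable in the plane at all but finitely many depths. In each case the invariant tori that carry the waves are nonlinearly unstable under subharmonic perturbations. In particular, the small diamond waves of Iooss and Plotnikov are spectrally and nonlinearly unstable. To our knowledge these are the first instability theorems for standing or doubly periodic solutions of the full water wave equations.
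\end{abstract}

\tableofcontents

\section{Introduction}

A wavetrain that meets a vertical wall head-on is reflected into a standing wave. If it meets the wall obliquely, or crosses a second wavetrain, the surface forms a doubly periodic pattern known as a short-crested or diamond wave. More wavetrains produce a motion that is quasi-periodic in time. After the Stokes wave, these are the basic patterns on the surface of a heavy fluid. Without surface tension their existence is a small divisor problem. It was solved for standing waves in \cite[Plotnikov--Toland]{PT} and \cite[Iooss--Plotnikov--Toland]{IPT}, for diamond waves in \cite[Iooss--Plotnikov]{IP}, and for quasi-periodic waves in \cite[Baldi--Berti--Haus--Montalto]{BBHM} and \cite[Feola--Giuliani]{FG}. The last two papers also prove linear stability under perturbations with the same spatial period as the wave.

For Stokes waves, longer perturbations are known to be destabilizing. This was discovered in \cite[Benjamin--Feir]{BF} and \cite[Zakharov]{Za}; see also \cite[Whitham]{Wh}. Proofs were given by \cite[Bridges--Mielke]{BM} in finite depth and by \cite[Nguyen--Strauss]{NS} in deep water, and the spectrum near the origin was determined in \cite[Berti--Maspero--Ventura]{BMV1,BMV2}. The theory now covers high-frequency instabilities \cite{HY,BCMV}, transverse perturbations \cite{CNS,BMR} and nonlinear growth \cite{ChenSu}. It has recently been extended to hydroelastic waves \cite[Hsiao--Li--Zhang--Zhu]{HLZZ}, to constant vorticity \cite{HHY} and to Wilton ripples \cite{HMPS}. In all these works the wave is steady in a moving frame and depends on one horizontal variable.

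For the other patterns the available theory is formal or numerical. Standing waves were studied through envelope equations in \cite[Okamura]{Ok} and \cite[Pierce--Knobloch]{PK}, and numerically in \cite{MR,Wi}. Instabilities of short-crested waves were computed in \cite{IK,BSKI} and predicted by modulation theory in \cite[Bridges--Laine-Pearson]{BL}. The survey \cite[Berti]{Be} notes that the quasi-periodic waves may lose their stability when the period of the perturbation is changed.

We know of no proof of any of these instabilities for the Euler equations. The proofs for Stokes waves start from a group of isolated eigenvalues. For a standing or quasi-periodic wave the linearized equations depend on time. For a diamond wave they are autonomous, but the unperturbed eigenvalues are in general not isolated. This paper proves the instability in all three cases by one argument.

\paragraph{Main results and growth rates.}
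Let $d\in\{1,2\}$ be the number of horizontal variables and $\tth\in(0,\infty]$ the depth. Set
\[
\omega(\xi):=\sqrt{|\xi|\tanh(\tth|\xi|)}.
\]
Fix a lattice $\Lambda\subset\R^d$, a set $S=\{k_1,\dots,k_N\}\subset\Lambda\setminus\{0\}$ of distinct wave vectors, and amplitudes $A_j>0$. Write $\omega_j:=\omega(k_j)$ and $I_j:=A_j^2/(2\omega_j)$. We study solutions that remain close to
\begin{equation}\label{torus}
\eta=\e\sum_{j}A_j\cos(k_j\cdot x-\theta_j),\qquad
\psi=\e\sum_{j}\frac{A_j}{\omega_j}\sin(k_j\cdot x-\theta_j),\qquad \theta\in\T^N .
\end{equation}

Two exceptional sets enter. We call $S$ \emph{non-resonant} if the relations
\begin{equation}\label{NR}
k_a+k_c=\ell+\ell',\qquad \omega_a+\omega_c=\omega(\ell)+\omega(\ell'),
\end{equation}
with $\ell,\ell'\in S$ or with $\ell=\ell'\in\Lambda\setminus\{0\}$, force $\{\ell,\ell'\}=\{k_a,k_c\}$. This always holds if $N=1$. It also holds if $N=2$ and $|k_1|=|k_2|$, because then $|k_1+k_2|/2<|k_1|$. So standing and diamond waves are non-resonant.

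Next, fix $R\ge3\max|k_j|$ with $\omega(R)\geq 2\max\omega_j+1$, and define the collision set
\begin{equation}\label{D}
\mathfrak D:=\bigcup_{\substack{m\ne m'\in\Lambda\setminus\{0\}\\ |m|,|m'|\le R}}
\big\{\nu\in\R^d:\ \nu\cdot\nabla\omega(m)=\nu\cdot\nabla\omega(m')\big\}.
\end{equation}
It is $\{0\}$ if $d=1$, and a finite union of lines if $d=2$.

For $k\neq0$ and a unit vector $e$, put $\mathtt t:=\tanh(\tth|k|)$, $v:=e\cdot\nabla\omega(k)$, $\omega_\tth:=(|k|^2-\omega(k)^4)/(2\omega(k))$ and
\begin{equation}\label{T}
T(k,e):=|k|^3\,\frac{9-10\mathtt t^2+9\mathtt t^4}{8\mathtt t^3}
-\frac{\tth\,\omega_\tth^2+2\omega_\tth v\,(k\cdot e)+(k\cdot e)^2}{\tth-v^2}.
\end{equation}
In deep water $T(k,e):=|k|^3$. This is the classical coefficient of \cite{BR,Ha} for a single wavetrain. The index and the growth rate of the $j$-th wave are
\begin{equation}\label{Ind}
\begin{gathered}
\mathrm{Ind}_j(\nu):=-\mathsf e_j(\mathsf e_j+2\mathsf n_j),\qquad
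\gamma_j(\nu):=\sqrt{\max(\mathrm{Ind}_j(\nu),0)},\\
\text{where}\quad \mathsf e_j:=\tfrac12\nabla^2\omega(k_j)[\nu,\nu],\qquad
\mathsf n_j:=I_j\,T(k_j,\nu/|\nu|).
\end{gathered}
\end{equation}

Theorem \ref{main} states that, at the Floquet exponent $\mu=\e\nu$ with $\nu\notin\mathfrak D$, there is exactly one direction growing at the rate $\e^2\gamma_j(\nu)+o(\e^2)$ for each $j$ with positive index. All other growth rates are at most $o(\e^2)$. Thus each constituent wave has the instability it would have alone, and the other waves cannot suppress it. Theorems \ref{linear} and \ref{nonlinear} deduce linear and nonlinear instability in three cases.
\begin{itemize}
\item In the plane, when $T(k_j,1)>0$ for some $j$. This is Whitham's condition $\tth|k_j|>1.363\ldots$, and it includes deep water.
\item In space, unless all the numbers $\tth|k_j|$ lie in a bounded discrete set. Numerically this set is the single point $0.380\ldots$ found by \cite[Hayes]{Ha}.
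\item In the plane, for standing waves, at all depths outside a finite set. Numerically this set is empty.
\end{itemize}
The numerical values play no part in the proofs. The results are for small amplitude, and they require a large Sobolev index that we have not computed; see Remark \ref{applications}.

\paragraph{Main ingredients and comparison with earlier work.}
Our starting point is the block-decoupling of \cite{HLZZ}, which goes back to \cite{BMV1,BMV2}. There the Benjamin--Feir block is separated from the long-wave block by a symplectic Lie transform. Its generator solves a Sylvester equation, which is solvable when the two blocks travel at different velocities. We use this mechanism without a preliminary spectral projection, and with time-dependent generators.

The infinitely many high frequencies are controlled by the sign of the symplectic form. This form is positive on waves with time factor $e^{-\im\omega t}$ and negative on waves with time factor $e^{\im\omega t}$. Interactions within one family preserve the norm, so their small divisors never have to be inverted. Only the coupling between the two families can produce growth, and at high frequency its divisors are large. Finitely many resonances remain. A Floquet exponent of size $\e$ detunes each of them by a difference of group velocities, which is much larger than the coupling $\e^2$. The only exceptions are the pairs of sidebands $k_j\pm\mu$, which share one group velocity. This decoupling is the rigorous counterpart of the mean-field picture of \cite{PK}.

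Several tools are borrowed. The symmetrization and the separation of the two families in Section \ref{sec3} follow ideas of \cite{ABZ,AB,BBHM}. Identifying coefficients through the uniqueness of a normal form is a device used in \cite{BFP,FG}. The invariant cone argument is classical \cite{Co}, and the nonlinear bootstrap is modelled on \cite{He,FSV}.

\section{The full Benjamin--Feir spectrum of multi-mode waves}\label{sec2}

\paragraph{The water wave problem.}
The fluid fills $\{-\tth<y<\eta(t,x)\}$, $x\in\R^d$, and gravity equals one. Let $\psi$ be the trace of the velocity potential and $G(\eta)$ the Dirichlet--Neumann operator. The equations are \cite{Za,CS}
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
The mean of $\eta$ is conserved and can be absorbed in the depth, and $\psi$ is defined up to a function of time. We therefore regard \eqref{WW} as an equation $u_t=X(u)$ on the space $\cH^s=\cH^s_\Lambda$ of real pairs $u=(\eta,\psi)\in H^s\times H^s$ with frequencies in $\Lambda\setminus\{0\}$. Throughout, $s\geq s_*$. The number $s_*$ depends only on $d$ and covers the loss of derivatives in the finitely many steps below.

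\paragraph{Multi-mode waves.}
\begin{definition}
An \emph{$(\e,\delta)$-wave} is a solution $u\in C([0,\infty);\cH^s)$ of \eqref{WW} whose distance in $\cH^s$ from the set \eqref{torus} is at most $\delta\e$ at all times.
\end{definition}
No periodicity in time is assumed. Standing waves correspond to $S=\{k,-k\}$, and diamond waves to $S=\{(1,\alpha),(1,-\alpha)\}$. A planar wave is also a solution with $d=2$, with any period in the second variable.

\paragraph{Linearization.}
Along a solution define
\[
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta,\qquad a:=1+B_t+V\cdot\nabla B .
\]
By \eqref{WW} these are functions of $u(t)$. For a perturbation $(\hat\eta,\hat\psi)$ let $\zeta:=\hat\eta$ and $\varphi:=\hat\psi-B\hat\eta$. The shape derivative formula \cite{La} gives the linearized system
\begin{equation}\label{lin}
\zeta_t=-\nabla\cdot(V\zeta)+G(\eta)\varphi,\qquad \varphi_t=-a\zeta-V\cdot\nabla\varphi .
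\end{equation}

\paragraph{Bloch--Floquet decomposition.}
For $\mu\in\R^d$ let $L^2_\mu$ be the space of sums $\sum_{\xi\in\Lambda+\mu}f_\xi e^{\im\xi\cdot x}$, with the $\ell^2$ norm of the coefficients. If $\mu\in\Lambda$ we discard the zero frequency. Put $\Omega:=\omega(D)$. System \eqref{lin} acts on the space $\mathfrak h_\mu$ of pairs $f=(\zeta,\varphi)$ with frequencies in $\Lambda+\mu$ and norm
\[
\|f\|^2:=\|\Omega^{-1/2}\zeta\|^2+\|\Omega^{1/2}\varphi\|^2 .
\]

\begin{theorem}[Complete Benjamin--Feir spectrum]\label{main}
Let $S$ be non-resonant and $\nu\notin\mathfrak D$. Let $\rho>0$ differ from all the $\gamma_j(\nu)$, and let $m_\rho$ be the number of $j$ with $\gamma_j(\nu)>\rho$. There exist $\e_0,\delta,C>0$ with the following property. For every $(\e,\delta)$-wave with $0<\e<\e_0$, and for $\mu=\e\nu$, there is a splitting $\mathfrak h_\mu=E^u\oplus E^c$ with $\dim E^u=m_\rho$ such that the solutions of \eqref{lin} satisfy, for all $t\geq0$,
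\begin{equation}\label{dich}
\begin{aligned}
\|f(t)\|&\ge C^{-1}e^{\rho\e^2t}\|f(0)\|&&\text{if }f(0)\in E^u,\\
\|f(t)\|&\le Ce^{\rho\e^2t}\|f(0)\|&&\text{if }f(0)\in E^c .
\end{aligned}
\end{equation}
The constants are locally uniform in $\nu$ and in the amplitudes $A_j$.
\end{theorem}

\begin{corollary}\label{floquet}
In Theorem \ref{main}, suppose that the wave has period $t_0$ in time. Then the spectrum of the monodromy operator in $\{|\lambda|>e^{\rho\e^2t_0}\}$ consists of exactly $m_\rho$ eigenvalues, counted with multiplicity. If the wave is traveling, the same holds for the spectrum of the linearized operator, in the moving frame, in $\{\Real\lambda>\rho\e^2\}$.
\end{corollary}

We next define the exceptional depths. For $d=2$ and $|k|=1$, let $e_*$ be a unit vector with $\nabla^2\omega(k)[e_*,e_*]=0$, and set $\mathfrak H:=\{\tth:T(k,e_*)=0\}$. The function $\tth\mapsto T(k,e_*)$ is analytic and tends to $1$ at infinity. So $\mathfrak H$ is bounded and discrete in $(0,\infty)$.

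For planar waves in shallow water we use one result on Stokes waves, namely \cite[Theorem 1.2]{BCMV} with $\mathtt p=2$. Let $\mu_*>0$ solve
\begin{equation}\label{mustar}
\omega(\mu_*)+\omega(\mu_*+2)=2\omega(1).
\end{equation}
There is an analytic function $\beta_{\rm St}$ on $(0,\infty)$, tending to $-\infty$ as $\tth\to0$, with the following property. If $\beta_{\rm St}(\tth)\ne0$, the $2\pi$-periodic Stokes wave of amplitude $\e$ has a Bloch eigenvalue of real part $|\beta_{\rm St}(\tth)|\e^2+o(\e^2)$ at a Floquet exponent $\mu_*+o(1)$. Since $T(1,1)\to1$ as $\tth\to\infty$, the set
\[
\mathfrak F:=\{\tth<\infty:\ T(1,1)\le0,\ \beta_{\rm St}(\tth)=0\}
\]
is finite. The only zero of $\beta_{\rm St}$ found numerically in \cite{BCMV} is $1.849\ldots$, and there $T(1,1)>0$.

\begin{theorem}[Linear instability]\label{linear}
Let $S$ be non-resonant, and assume one of the following:
\begin{enumerate}
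\item[(i)] $d=1$ and $T(k_j,1)>0$ for some $j$;
\item[(ii)] $d=2$ and $\tth|k_j|\notin\mathfrak H$ for some $j$;
\item[(iii)] $d=1$, $\Lambda=\Z$, $S=\{1,-1\}$ and $\tth\notin\mathfrak F$.
\end{enumerate}
Then there exist $\rho,\e_0,\delta,C>0$ such that, for every $(\e,\delta)$-wave with $0<\e<\e_0$ and all $\mu$ in a nonempty open set, \eqref{dich} holds with $E^u\neq\{0\}$. A time-periodic wave then has a Floquet multiplier outside the unit circle, and a traveling wave has an unstable Bloch eigenvalue.
\end{theorem}

By an \emph{invariant torus} we mean the image $\cO$ of a continuous map $\mathbf u:\T^n\to\cH^s$ that is a $C^1$ embedding into $\cH^1$, and such that $t\mapsto\mathbf u(\vartheta+\tilde\omega t)$ solves \eqref{WW} for all $\vartheta$ and a fixed $\tilde\omega\in\R^n$. For example, the space and time translates of a time-periodic or traveling wave form an invariant torus.

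\begin{theorem}[Nonlinear instability]\label{nonlinear}
In the setting of Theorem \ref{linear}, let $\cO$ be an invariant torus whose orbits are $(\e,\delta)$-waves with $\e<\e_0$. There exist an integer $q$, a number $\delta_1>0$ and data $u_n\in\cH^{22}_{\Lambda/q}$ with $\operatorname{dist}_{H^{22}}(u_n,\cO)\to0$ such that no solution of \eqref{WW} starting at $u_n$ stays within $\delta_1$ of $\cO$ in $H^{20}$ for all $t\ge0$.
\end{theorem}

\begin{remark}\label{applications}
By \cite[Theorem 1.3]{IP}, for almost every $\alpha>0$ and every $l\geq23$, there is a set of amplitudes accumulating at zero for which deep water carries a diamond wave. Up to $O(\e^2)$ in $H^l$, it has the form \eqref{torus} with two wave vectors of length $\sqrt{1+\alpha^2}$. Taking $l\geq s$, we conclude that all these waves are spectrally and nonlinearly unstable when $\e$ is small.

The standing waves of \cite{PT,IPT} and the quasi-periodic waves of \cite{BBHM,FG} also have the form \eqref{torus} up to $o(\e)$. Our theorems apply to them when they are constructed in $\cH^s$ with $s\geq s_*$, and when $S$ and $\tth$ satisfy the hypotheses above. We have not compared $s_*$ with the particular indices fixed in those papers. In \cite{BBHM} the depth varies with the amplitude. The constants of Theorem \ref{main} are locally uniform in $\tth$ too, except at the isolated depths where one of the finitely many divisors in Lemmas \ref{phases} and \ref{resonances} vanishes at $\mu=0$ without vanishing identically in $\tth$.
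\end{remark}

\noindent\textbf{Notation.} The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $(\e,\delta)\to0$, uniformly in time and in the wave. For operators they refer to the norm on $L^2_\mu\times L^2_\mu$, unless stated otherwise.

\section{Perturbative Approach to the Separated Frequencies}\label{sec3}

Fix $c_0>0$ smaller than half the length of the shortest nonzero vector of $\Lambda$. Let $\Pi$ be the projector on the frequencies $|\xi|\ge c_0$, and let $\Pi_0:=1-\Pi$. Either $\Pi_0=0$, or $\Pi_0$ projects on a single frequency, which we take to be $\mu$. We call it the \emph{long mode} and write $\varpi:=\omega(\mu)$. We denote by $\Pi_{\le L}$ the projector on $|\xi|\le L$.

\paragraph{Symbols.}
The symbol of an operator $\mathsf A$ on $L^2_\mu$ is defined by $\mathsf Ae^{\im\xi\cdot x}=\sum_{\ell\in\Lambda}\mathsf a(\ell,\xi)e^{\im(\xi+\ell)\cdot x}$. Let $\partial^\alpha$ denote finite differences in $\xi$ along a basis of $\Lambda$, and set
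\[
|\mathsf A|_{m,n}:=\sum_{\ell\in\Lambda}\jb\ell^{n}\max_{|\alpha|\le n}\sup_\xi\,\jb\xi^{|\alpha|-m}|\partial^\alpha\mathsf a(\ell,\xi)| .
\]
This controls the norm from $H^{r+m}$ to $H^r$ for $|r|\le n$. The symbol of $\mathsf A\mathsf A'$ is $\sum_{\ell'}\mathsf a(\ell-\ell',\xi+\ell')\mathsf a'(\ell',\xi)$. Peetre's inequality gives, with $n'$ depending only on $n,m,m'$,
\begin{equation}\label{calc}
\begin{gathered}
|\mathsf A\mathsf A'|_{m+m',n}\le C|\mathsf A|_{m,n}|\mathsf A'|_{m',n'},\qquad
|\mathsf A^*|_{m,n}\le C|\mathsf A|_{m,n'},\\
|[\mathsf A,\mathsf A']|_{m+m'-1,n}\le C|\mathsf A|_{m,n'}|\mathsf A'|_{m',n'} .
\end{gathered}
\end{equation}
For the last bound, write $\mathsf a(\ell,\xi+\ell')-\mathsf a(\ell,\xi)$ as a sum of first differences. The first bound loses nothing on the left factor. Hence $|\mathsf A^j|_{0,n}\le(C|\mathsf A|_{0,n'})^j$, and power series of small operators of order zero converge.

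A family $\mathsf A(u)$ belongs to $\Sigma^m$ if it is covariant under translations and if, for every $n$, it is analytic and bounded for $|\cdot|_{m,n}$ on a ball around zero in some $\cH^{s(n)}$, uniformly in $\mu$. Besides the rules \eqref{calc}, the class $\Sigma^m$ is stable under the time derivative $\mathsf A\mapsto \de\mathsf A(u)[X(u)]$. We will use only finitely many seminorms. By Appendix \ref{appA},
\begin{equation}\label{Y}
a=1+Y_1,\qquad G(\eta)=\Omega(1+Y_2)\Omega,\qquad Y_i=Y_i^*\in\Sigma^0,\quad Y_i(0)=0 .
\end{equation}

\paragraph{Separation of the two families.}
Let $J:=\operatorname{diag}(1,-1)$. In the flat coordinates
\begin{equation}\label{flat}
z_\pm=\tfrac1{\sqrt2}\big(\Omega^{-1/2}\zeta\pm\im\,\Omega^{1/2}\varphi\big),
\end{equation}
system \eqref{lin} reads $\im z_t=J\mathcal Kz$, where
\begin{equation}\label{form}
(\mathcal Kz,z)=(a\zeta,\zeta)+(G(\eta)\varphi,\varphi)+2\Real(V\cdot\nabla\varphi,\zeta).
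\end{equation}
We call a matrix of operators $\cM$ \emph{Hamiltonian} if $J\cM$ is symmetric. The substitution $z=e^Fz'$ turns $\im z_t=\cM z$ into the equation with matrix
\begin{equation}\label{Lie}
\cM+\int_0^1e^{-rF}Ze^{rF}\,\de r,\qquad Z:=[\cM,F]-\im F_t .
\end{equation}
If $JF$ is skew-adjoint, then $e^F$ is symplectic and the Hamiltonian property is preserved.

\begin{proposition}\label{separation}
For $u$ small in $\cH^s$, uniformly in $\mu$, there is a change of variables $z=\Phi(u)(\zeta,\varphi)$ that transforms \eqref{lin} into $\im z_t=\cM(u)z$. It is the composition of \eqref{flat} with a matrix in $\Sigma^0$ that equals the identity at $u=0$. The matrix $\cM$ is Hamiltonian, $\cM(0)=J\Omega$, and:
\begin{enumerate}
\item[(a)] $\cM=\cV\,\mathrm{Id}+\cM'$ with $\cV\in\Sigma^1$. The diagonal blocks of $\cM'$ are in $\Sigma^{1/2}$ and its off-diagonal blocks are in $\Sigma^{-1/2}$.
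\item[(b)] $\Pi_0(\cM-J\Omega)$ and $(\cM-J\Omega)\Pi_0$ belong to $\varpi^{1/2}\Sigma^{-n}$ for all $n$. Their terms linear in $u$ are the same as for $J\mathcal K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde Y_i:=\Pi Y_i\Pi$, which differs from $Y_i$ by a smoothing family. Define the self-adjoint family
\[
M:=(1+\tilde Y_1)^{-1/8}(1+\tilde Y_2)^{1/4}(1+\tilde Y_1)^{-1/8}\in\Sigma^0 .
\]
Put $\zeta=\Omega^{1/2}M\zeta'$ and $\varphi=\Omega^{-1/2}M^{-1}\varphi'$. Then $\zeta'_t=W^*\zeta'+P_2\varphi'$ and $\varphi'_t=-P_1\zeta'-W\varphi'$, where
\begin{gather*}
P_1=M\Omega^{1/2}(1+Y_1)\Omega^{1/2}M,\qquad P_2=M^{-1}\Omega^{1/2}(1+Y_2)\Omega^{1/2}M^{-1},\\
W=M\Omega^{1/2}\,V\cdot\nabla\,\Omega^{-1/2}M^{-1}-M_tM^{-1}.
\end{gather*}
Commutators gain one order. Hence $P_1-P_2\in\Sigma^{-1/2}$ and $W-V\cdot\nabla\in\Sigma^0$, so that $W+W^*\in\Sigma^0$. In the variables $(\zeta'\pm\im\varphi')/\sqrt2$ the matrix is
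\[
\begin{pmatrix}\cV+P&K\\-K^*&\cV-P\end{pmatrix},\qquad
\cV=\frac{W-W^*}{2\im},\quad P=\frac{P_1+P_2}2,\quad K=\frac{P_1-P_2+\im(W+W^*)}2\in\Sigma^0 .
\]
On the range of $\Pi$ write $\Pi P\Pi=\Omega^{1/2}(1+P')\Omega^{1/2}$, where $P'\in\Sigma^0$ vanishes at $u=0$. Set
\[
F':=-\tfrac12\Omega^{-1/2}(1+P')^{-1}\Omega^{-1/2}\Pi K\Pi\in\Sigma^{-1/2},\qquad
F:=\begin{pmatrix}0&F'\\F'^*&0\end{pmatrix}.
\]
In \eqref{Lie}, $Z$ has order zero. Its upper right block is $[\cV,F']+PF'+F'P-\im F'_t$, which equals $-K$ modulo $\Sigma^{-1/2}$. Moreover $e^{-rF}Ze^{rF}-Z$ has order $-1/2$. This proves (a).

In flat coordinates, the row and the column of the long mode in $J\mathcal K-J\Omega$ contain a factor $\varpi^{1/2}$ or $\mu\varpi^{-1/2}$, and $|\mu|\le C\varpi$. The transformations $M$ and $e^F$ commute with $\Pi$ and act as the identity on the long mode. They only multiply this row and column by a matrix in $\Sigma^0$ that equals the identity at $u=0$. This proves (b).
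\end{proof}

The diagonal part of $\cM$ is symmetric and its off-diagonal part $\cM^{\rm off}$ is bounded. The usual energy estimates give a propagator $U(t,t')$ on $L^2$ and on $H^1$. The diagonal part alone generates a unitary propagator $U^{\rm d}$, and
\begin{equation}\label{Duhamel}
U(t,0)=U^{\rm d}(t,0)-\im\int_0^tU(t,t')\,\cM^{\rm off}(t')\,U^{\rm d}(t',0)\,\de t' .
\end{equation}
Since $\cM^{\rm off}$ is compact and continuous in time, $U(t,0)$ is the sum of a unitary and a compact operator.

\paragraph{Absence of three-wave resonances.}
\begin{lemma}\label{divisors}
As a function of $|\xi|$, $\omega$ is increasing and strictly concave. Hence it is strictly subadditive, and $\nabla\omega$ is injective on $\R^d\setminus\{0\}$. Let $\ell\in\Lambda\setminus\{0\}$ and $\sigma,\sigma',\tau=\pm$.
\begin{enumerate}
\item[(a)] For $|\xi|,|\xi+\ell|\geq c_0$, the function $(\sigma\omega(\xi+\ell)-\sigma'\omega(\xi)-\tau\omega(\ell))^{-1}$ is a symbol in $\xi$ of order $0$ if $\sigma=\sigma'$, and of order $-1/2$ otherwise. Its seminorms grow polynomially in $\ell$.
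\item[(b)] For small $\mu$, $|\omega(\ell+\mu)\pm\omega(\ell)\pm\varpi|\geq c\varpi$ for all choices of signs, uniformly in $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Concavity is clear in deep water. In finite depth, with $x=\tth|\xi|$ and $\mathtt t=\tanh x$,
\[
-4\omega^3\omega''=(\mathtt t-x(1-\mathtt t^2))^2+4x^2\mathtt t^2(1-\mathtt t^2)>0 .
\]
So $\omega(r)+\omega(r')-\omega(r+r')$ is positive and increasing in $r,r'>0$. The divisor in (a) therefore has modulus at least $2\omega(c_0)-\omega(2c_0)>0$. If $\sigma\neq\sigma'$, it also has modulus at least $\omega(\xi)-\omega(\ell)$, hence at least $c\jb\xi^{1/2}\jb\ell^{-1/2}$. The differences are estimated by differentiation when $|\xi|\ge C\jb\ell$, and by the uniform bound otherwise. For (b), note that $|\omega(\ell+\mu)-\omega(\ell)|\le\omega'(c_0)|\mu|$, while $\varpi/|\mu|\to\sqrt\tth>\omega'(c_0)$ as $\mu\to0$.
\end{proof}

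Let $u^\pm_\ell$ be the Fourier coefficients of the coordinates \eqref{flat} of $u=(\eta,\psi)$, so that $u^-_\ell=\overline{u^+_{-\ell}}$. Expand $X(u)=X_1u+X_2(u,u)+\cdots$, where $X_1$ multiplies $u^\tau_\ell$ by $-\im\tau\omega(\ell)$. By Lemma \ref{divisors}(a) with $\mu=0$, there is a symmetric bilinear map $Q$, losing finitely many derivatives, such that $X_2(u,u)+2Q(u,X_1u)=X_1Q(u,u)$. Along an $(\e,\delta)$-wave, $b:=u+Q(u,u)$ satisfies
\begin{equation}\label{b}
u=b-Q(b,b)+O(\e^3),\qquad b_t=X_1b+\tilde X_3(b,b,b)+O(\e^4)
\end{equation}
in a Sobolev norm of index $s$ minus a fixed number. Here $\tilde X_3$ is symmetric and trilinear. Put $b_j:=b^+_{k_j}$, and let $b^S$ be the part of $b$ with coordinates $b_j$ and $\bar b_j=b^-_{-k_j}$. Then
\begin{equation}\label{bS}
b=b^S+o(\e),\qquad |b_j|=\e\sqrt{I_j}+o(\e).
\end{equation}

By translation covariance, the Taylor coefficients in $b$ of our matrices are sums of \emph{monomials}. A monomial is a multiple of $b^{\tau_1}_{\ell_1}\cdots b^{\tau_n}_{\ell_n}$ placed in an entry $(\sigma,\xi)\leftarrow(\sigma',\xi')$ with $\xi-\xi'=\sum\ell_i$. Its \emph{divisor} is
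\[
\Delta:=\sigma\omega(\xi)-\sigma'\omega(\xi')-\sum_i\tau_i\omega(\ell_i).
\]
The time-dependent Sylvester operator
\[
\mathscr SF:=[J\Omega,F]-\im\,\de F(b)[X_1b]
\]
multiplies each monomial by its divisor. Taking adjoints changes the sign of the divisor. So if we solve $\mathscr SF=-\cN$ by division, with $\cN$ Hamiltonian, then $JF$ is skew-adjoint.

Let $\cC(b)$ be the part of $\cM-\Pi\cM\Pi$ that is linear in $b$. It couples the long mode to the other modes, and it satisfies $\Pi_0\cC\Pi_0=0$ because $b$ has no zero frequency.

\begin{proposition}\label{triads}
Assume that $\Pi_0=0$ or $|\mu|\le C\e$. Along an $(\e,\delta)$-wave, a symplectic change of variables close to the identity brings $\cM$ to the form
\begin{equation}\label{M1}
J\Omega+\cA+\cB_2(b,b)+\cC(b)+O(\e^{17/8}).
\end{equation}
Here $\cA=\Pi\cA\Pi$ is symmetric and block-diagonal, and $\cB_2=\Pi\cB_2\Pi$ is quadratic, Hamiltonian, off-diagonal and of order $-1/2$. Moreover
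\begin{equation}\label{A}
\cA\jb D^{-1}=O(\e),\qquad (\cA-\cA_2(b,b))\jb D^{-11}=O(\e^{17/8}),
\end{equation}
for a symmetric quadratic family $\cA_2$ of order one. The families $\cA_2$ and $\cB_2$ do not depend on the wave or on $S$.
\end{proposition}

\begin{proof}
Insert \eqref{b} in $\cM$. Split the linear term of $\Pi\cM\Pi$ into its diagonal part $\cA_1$ and its off-diagonal part $\cB_1$. By Lemma \ref{divisors}(a), the equations $\mathscr SF^{\rm d}=-\cA_1$ and $\mathscr SF^{\rm o}=-\cB_1$ have solutions of orders $1$ and $-1$, acting on the range of $\Pi$.

First conjugate by $e^{F^{\rm o}}$. By Proposition \ref{separation}(a), the matrix $Z$ in \eqref{Lie} has order $-1/2$, and its linear term is $-\cB_1$. Since $\varpi\le|\mu|^{1/2}$, Proposition \ref{separation}(b) shows that $\cC=O(\e^{5/4})$, and that the higher terms involving the long mode are $O(\e^{9/4})$. We obtain
\[
J\Omega+\cA^\circ+\cB_2+\cC+O(\e^{9/4}),
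\]
where $\cA^\circ=\cA_1+\cA_2^\circ+O(\e^3)$ in the seminorms of order one.

Next let $L:=\e^{-1/8}$ and conjugate by $e^F$ with $F:=\Pi_{\le L}F^{\rm d}\Pi_{\le L}=O(\e L)$. This operator is unitary and block-diagonal. It changes $\cB_2+\cC$ by $O(\e^{9/4}L)=O(\e^{17/8})$. Put $\cA_1^L:=\Pi_{\le L}\cA_1\Pi_{\le L}$. Since $\cA^\circ\Pi_{\le L}=O(\e L)$, formula \eqref{Lie} transforms $J\Omega+\cA^\circ$ into $J\Omega+\cA$ with
\[
\cA=\cA^\circ-\cA_1^L+[\cA_1-\tfrac12\cA_1^L,F]+O(\e^3L^3).
\]
The commutator is $O(\e^2L^2)$, which gives the first bound in \eqref{A}. Also $(\cA_1-\cA_1^L)\jb D^{-11}=O(\e L^{-10})$. Removing the cutoffs from the commutator, after multiplication by $\jb D^{-11}$, costs $O(\e^2L^{-9})$. The second bound follows with $\cA_2:=\cA_2^\circ+\frac12[\cA_1,F^{\rm d}]$.
\end{proof}

\section{Matrix Representation of $\cM$ on the Sidebands}\label{sec4}

In this section $S$ is non-resonant. We compute the coefficients that will survive the decoupling.

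\begin{lemma}[Phases]\label{phases}
The monomials of frequency $\omega_j$ in the $(+,k_j)$ component of $\tilde X_3(b^S,b^S,b^S)$ add up to $-\im\sum_aT_{ja}|b_a|^2b_j$. The $T_{ja}$ are real, and $T_{jj}$ is the first term of \eqref{T} at $k=k_j$. There are $C^1$ functions $\theta_j(t)$ with
\begin{equation}\label{theta}
b_j=\e\sqrt{I_j}\,e^{-\im\theta_j}+o(\e),\qquad \dot\theta_j=\omega_j+\e^2\sum_aT_{ja}I_a+o(\e^2).
\end{equation}
\end{lemma}

\begin{proof}
A monomial with wave vector $k_j$ and frequency $\omega_j$ has exactly one conjugated factor, by strict subadditivity. By \eqref{NR} it is $|b_a|^2b_j$. The reversibility of \eqref{WW} under $(\eta,\psi)(x)\mapsto(\eta,-\psi)(-x)$ acts on the coordinates $u^\tau_\ell$ as complex conjugation. Hence the coefficients of $\tilde X_3$ are imaginary.

The other monomials in $b^S$ are finite in number and have nonzero divisors. Adding a cubic polynomial in $b^S$ to $b_j$ removes them. By \eqref{b} and \eqref{bS}, the new variable satisfies
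\[
\partial_t\tilde b_j=-\im\Big(\omega_j+\e^2\sum_aT_{ja}I_a\Big)\tilde b_j+o(\e^3).
\]
Take $\theta_j:=-\arg\tilde b_j$.

The coefficient $T_{jj}$ depends only on $k_j$ and $\tth$. Apply \eqref{theta} to the Stokes wave with wave vector $k_j$, zero mean level and periodic potential. Its frequency is \cite[Section 13.13]{Wh}
\[
\omega_j\Big(1+\e^2A_j^2|k_j|^2\,\frac{9-10\mathtt t^2+9\mathtt t^4}{16\mathtt t^4}\Big)+o(\e^2).
\]
Since $A_j^2=2\omega_jI_j$ and $\omega_j^2=|k_j|\mathtt t$, this gives $T_{jj}$.
\end{proof}

From now on $\mu=\e\nu$. The \emph{sidebands} of the $j$-th wave are the coordinates
\[
y_j^+:=z_+(k_j+\mu),\qquad y_j^-:=z_-(-k_j+\mu).
\]
By the \emph{principal part} of a quadratic matrix on $(y_j^+,y_j^-)$ we mean the monomials $|b_a|^2$ on the diagonal, $b_j^2$ in the upper right entry and $\bar b_j^2$ in the lower left entry. Set
\[
\mathsf B_j:=\begin{pmatrix}|b_j|^2&b_j^2\\-\bar b_j^2&-|b_j|^2\end{pmatrix}.
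\]

\begin{lemma}[Local interaction]\label{local}
The principal part of $\cA_2+\cB_2$ on $(y_j^+,y_j^-)$ is
\[
\Big(\sum_aT_{ja}|b_a|^2\Big)J+T_{jj}\mathsf B_j+o(\e^2).
\]
\end{lemma}

\begin{proof}
All transformations so far commute with $\Pi$, and they are built from the compression of \eqref{lin} to the range of $\Pi$. With $G_0=\Omega^2$, the first Taylor terms of $G$ are \cite{CS}
\begin{equation}\label{G12}
G_1=D\cdot\eta D-G_0\eta G_0,\qquad
G_2=-\tfrac12\big(|D|^2\eta^2G_0+G_0\eta^2|D|^2-2G_0\eta G_0\eta G_0\big).
\end{equation}
It follows that each coefficient of $\cA_2+\cB_2$ is continuous in $\mu$ near $0$. At $\mu=0$ the compressed system is the linearization of $u_t=X(u)$ on $\cH^s$, written in the unknowns $(\zeta,\varphi)$.

So at $\mu=0$ we have two formal conjugations of this linearization, up to cubic terms in $b$. Ours, without the cutoff $\Pi_{\le L}$, leads to $J\Omega+\cA_2+\cB_2$. The differential of $u\mapsto u+Q(u,u)$ leads to $J\Omega+3\im\tilde X_3(b,b,\cdot)$. Let $1+S_1(b)+S_2(b,b)+\cdots$ conjugate one to the other. At first order $\mathscr SS_1=0$, so $S_1=0$ by Lemma \ref{divisors}(a). At second order the two quadratic terms differ by $\mathscr SS_2$. They therefore agree on monomials with zero divisor, and these include the principal part.

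Differentiating $\sum_aT_{ja}|b_a|^2b_j$ with respect to $b_j$ and $\bar b_j$ gives the first row. The second follows by complex conjugation.
\end{proof}

By Proposition \ref{separation}(b) and Lemma \ref{divisors}(b), the equation $\mathscr SF_0=-\cC$ has a solution, and
\begin{equation}\label{F0}
\|\cC\|\le C\e\varpi^{1/2},\qquad
\|\jb D^{11}F_0\|+\|F_0\jb D^{11}\|\le C\e\varpi^{-1/2}\le C\e^{1/2}.
\end{equation}

\begin{lemma}[Interaction with the long mode]\label{long}
The principal part of $\frac12[\cC,F_0]$ on $(y_j^+,y_j^-)$ is
\[
\big(T(k_j,\nu/|\nu|)-T_{jj}\big)\mathsf B_j+o(\e^2).
\]
\end{lemma}

\begin{proof}
Drop the index $j$, and write $\omega=\omega(k)$ and $v_\mu=\mu\cdot\nabla\omega(k)$. The sidebands are coupled to the long mode by $b$ and $\bar b$. If $-k\in S$, they are also coupled to it by the amplitude of that wave. The divisors of these last terms are close to $\pm2\omega$, so they contribute only $O(\e^2\varpi)$ to the principal part.

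We compute the other terms from \eqref{form}. At first order $a-1=-G_0\eta$, $V=\nabla\psi$, and $G-G_0=G_1$. The coefficients of $e^{\im k\cdot x}$ in $\eta$ and $\psi$ are $(\omega/2)^{1/2}b$ and $-\im(2\omega)^{-1/2}b$. Up to a relative error $O(\mu)$, the coefficients of $e^{\im(\pm k+\mu)\cdot x}$ in $\zeta$ and $\varphi$ are $(\omega/2)^{1/2}y^\pm$ and $\mp\im(2\omega)^{-1/2}y^\pm$.

Let $\mathsf m:=\bar by^++by^-$. To leading order, the coefficients of $e^{\im\mu\cdot x}$ in
\[
(a-1)\zeta,\qquad V\cdot\nabla\varphi,\qquad V\zeta,\qquad G_1\varphi
\]
are respectively
\[
-\frac{\omega^3}2\mathsf m,\qquad\frac{|k|^2}{2\omega}\mathsf m,\qquad\frac k2\mathsf m,\qquad-\frac\im2(k\cdot\mu)\mathsf m .
\]
In the last one the error is $O(\e\varpi^2|y|)$. Let $(\zeta_0,\varphi_0)$ be the long mode and $z^\pm_0$ its flat coordinates. The coupling in \eqref{form} is then
\[
2\Real\big[\bar{\mathsf m}\,(\omega_\tth\zeta_0+\im(k\cdot\mu)\varphi_0)\big]
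=2\Real\sum_{\sigma=\pm}c_\sigma\,\bar{\mathsf m}\,z_0^\sigma,\qquad
c_\sigma:=\frac{\omega_\tth\varpi+\sigma\,k\cdot\mu}{\sqrt{2\varpi}},
\]
with errors $O(\varpi^{3/2})$ in the coefficients $c_\sigma$.

Thus $\cC$ sends $z_0^\sigma$ to $c_\sigma(b,-\bar b)z_0^\sigma$ on the sidebands, and sends the sidebands to $\sigma c_\sigma\mathsf m$ on $z_0^\sigma$. The divisors of these two terms are $\mp(\sigma\varpi-v_\mu)+O(|\mu|^2)$. The principal part of $\frac12[\cC,F_0]$ is therefore $\mathsf B_j$ times
\[
-\sum_{\sigma=\pm}\frac{c_\sigma^2}{\varpi-\sigma v_\mu}
=-\frac{\omega_\tth^2\varpi^2+2\omega_\tth v_\mu(k\cdot\mu)+(k\cdot\mu)^2}{\varpi^2-v_\mu^2},
\]
up to $o(\e^2)$. In finite depth $\varpi^2/|\mu|^2\to\tth$, and we obtain the second term of \eqref{T}. In deep water $\omega_\tth=0$ and $\varpi^2=|\mu|$, so the limit is zero.
\end{proof}

\section{Block-Decoupling}\label{sec5}

\paragraph{Decoupling of the long mode.}
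Conjugate \eqref{M1} by $e^{F_0}$. By \eqref{A}, $\cA\jb D^{-11}=O(\e^2)$. With \eqref{F0} and the symmetry of $\cA$, this gives $[\cA,F_0]=O(\e^{5/2})$. By \eqref{b}, replacing $b_t$ by $X_1b$ in $\partial_tF_0$ costs $O(\e^{5/2})$ as well. Hence in \eqref{Lie}
\[
Z=-\cC+[\cC,F_0]+O(\e^{5/2}).
\]
Since $\|\cC\|\|F_0\|\le C\e^2$, the new matrix is
\begin{equation}\label{M2}
J\Omega+\cA+\cB_2+\tfrac12[\cC,F_0]+O(\e^{17/8}).
\end{equation}

\paragraph{Decoupling by group velocities.}
Let $\cP$ be the projector on the $2N$ sidebands, and put $\cP^\perp:=1-\cP$ and $\cA^\perp:=\cP^\perp\cA\cP^\perp$. By \eqref{A} and \eqref{bS}, the matrix \eqref{M2} equals
\[
J\Omega+\cA^\perp+\cN+o(\e^2),\qquad
\cN:=\Big(\cA_2-\cP^\perp\cA_2\cP^\perp+\cB_2+\tfrac12[\cC,F_0]\Big)\Big|_{b=b^S}.
\]
The matrix $\cN$ is Hamiltonian, commutes with $\Pi$, and is $O(\e^2)$. Write $b_a^+=b_a$ and $b_a^-=\bar b_a$. The monomials of $\cN$ are multiples of $b_a^\tau b_c^{\tau'}$ in entries $(\sigma,\ell+\mu)\leftarrow(\sigma',\ell'+\mu)$, with $\ell-\ell'=\tau k_a+\tau'k_c$.

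\begin{lemma}\label{resonances}
Let $\nu\notin\mathfrak D$. If $\max(|\ell|,|\ell'|)>R$, the divisor satisfies $|\Delta|\geq c\jb\ell^{1/2}$. Otherwise $|\Delta|\geq c\e$, except for the monomials $|b_a|^2$ on the diagonal, $b_j^2$ in $y_j^+\leftarrow y_j^-$, and $\bar b_j^2$ in $y_j^-\leftarrow y_j^+$.
\end{lemma}

\begin{proof}
If $\max(|\ell|,|\ell'|)>R$, the monomial belongs to $\cB_2$, so $\sigma\ne\sigma'$. The bound follows from the choice of $R$. Finitely many monomials remain.

If $\ell=\ell'=0$, then $\omega_a=\omega_c$ and $\Delta=(\sigma-\sigma')\varpi-(\tau+\tau')\omega_a$. This has modulus at least $c\e$ unless $\sigma=\sigma'$ and $\tau=-\tau'$. In that case $a=c$ and the monomial is $|b_a|^2$ on the diagonal.

If $\ell,\ell'\neq0$, let $\Delta_0$ be the divisor at $\mu=0$. Since $\nabla\omega$ is odd,
\[
\Delta=\Delta_0+\e\,\nu\cdot\big(\nabla\omega(\sigma\ell)-\nabla\omega(\sigma'\ell')\big)+O(\e^2).
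\]
By \eqref{D}, $|\Delta|\ge c\e$ unless $\Delta_0=0$ and $\sigma\ell=\sigma'\ell'=:m$. Assume these two equalities. If $\sigma=\sigma'$, the monomial is again $|b_a|^2$ on the diagonal. If $\sigma=-\sigma'$, then
\[
2m=\sigma\tau k_a+\sigma\tau'k_c,\qquad 2\omega(m)=\sigma\tau\omega_a+\sigma\tau'\omega_c .
\]
Strict subadditivity forces $\tau=\tau'=\sigma$. Then \eqref{NR} gives $a=c$ and $m=k_a$.
\end{proof}

Let $\cN_0$ be the sum of the exceptional monomials, and solve $\mathscr SF_2=\cN_0-\cN$. By Lemma \ref{resonances}, $F_2$ is the sum of two terms. The first has size $O(\e)$ and involves only $|\ell|,|\ell'|\le R$. The second has size $O(\e^2)$ as an operator from $L^2$ to $H^1$, and so does its adjoint. The two bounds in \eqref{A} then give $[\cA^\perp,F_2]=O(\e^3)$. Also $[\cN,F_2]=O(\e^3)$, and replacing $b_t$ by $X_1b$ in $\partial_tF_2$ costs $O(\e^3)$. Conjugation by $e^{F_2}$ therefore yields
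\begin{equation}\label{M3}
J\Omega+\cA^\perp+\cN_0+o(\e^2).
\end{equation}

The diagonal entries of $\cN_0$ are real. So, up to the remainder, \eqref{M3} is the direct sum of a symmetric operator on the range of $\cP^\perp$ and of $N$ blocks of size two. By Lemmas \ref{local} and \ref{long}, the $j$-th block is
\[
\begin{pmatrix}\omega(k_j+\mu)&0\\0&-\omega(k_j-\mu)\end{pmatrix}
+\Big(\sum_aT_{ja}|b_a|^2\Big)J+T(k_j,\nu/|\nu|)\,\mathsf B_j+o(\e^2).
\]
Substitute $y_j^\pm=e^{\mp\im\theta_j-\im t\mu\cdot\nabla\omega(k_j)}\tilde y_j^\pm$. By \eqref{theta}, the sum over $a$ cancels against the frequency shift of the carrier. We obtain
\begin{equation}\label{block}
\partial_t\tilde y_j=\e^2\mathsf L_j\tilde y_j+o(\e^2)\|z\|,\qquad
\mathsf L_j:=-\im\begin{pmatrix}\mathsf e_j+\mathsf n_j&\mathsf n_j\\-\mathsf n_j&-\mathsf e_j-\mathsf n_j\end{pmatrix}.
\end{equation}
The eigenvalues of $\mathsf L_j$ are $\pm\sqrt{\mathrm{Ind}_j(\nu)}$. The remaining component $w:=\cP^\perp z$ satisfies
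\begin{equation}\label{rest}
\frac{\de}{\de t}\|w\|^2=o(\e^2)\|z\|^2 .
\end{equation}
All the changes of variables preserve $H^1$. So \eqref{rest} holds for $H^1$ solutions and, in integrated form, for all solutions by density.

\paragraph{Invariant cones and proof of the main result.}
\begin{proof}[Proof of Theorem \ref{main}]
The changes of variables and their inverses are uniformly bounded, so we may work in the final variables. Let $\mathsf L:=\bigoplus_j\mathsf L_j$. Split $\tilde y=(p,y')$ according to the eigenvalues of $\mathsf L$ with real part above and below $\rho$. Then $p\in\mathbb C^{m_\rho}$. For some $\kappa\in(0,\rho)$ we can choose Hermitian norms such that
\[
\Real(\mathsf Lp,p)\geq(\rho+\kappa)|p|^2,\qquad \Real(\mathsf Ly',y')\le(\rho-\kappa)|y'|^2 .
\]
Put $p':=(y',w)$ and $\mathcal Q:=|p|^2-\|p'\|^2$, and use the equivalent norm $\|z\|^2=|p|^2+\|p'\|^2$. For small $\e$ and $\delta$, \eqref{block} and \eqref{rest} give
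\begin{equation}\label{cone}
\dot{\mathcal Q}\geq2\rho\e^2\mathcal Q,\qquad
\frac{\de}{\de t}\|p'\|^2\le2(\rho-\kappa)\e^2\|p'\|^2+\kappa\e^2\|z\|^2 .
\end{equation}
Let $E^u:=\{p'(0)=0\}$. For these data $\|z(t)\|^2\geq\mathcal Q(t)\geq e^{2\rho\e^2t}\|z(0)\|^2$, which is the first bound in \eqref{dich}.

In particular, for each $t_1$ the map $p(0)\mapsto p(t_1)$ is injective on $E^u$, hence bijective. So there is a linear map $K_{t_1}$ such that the solution with data $(K_{t_1}p',p')$ has $p(t_1)=0$. By \eqref{cone}, this solution has $\mathcal Q\le0$ on $[0,t_1]$. Thus $\|K_{t_1}\|\le1$. The range is finite-dimensional, so a subsequence converges pointwise as $t_1\to\infty$.

Let $E^c$ be the graph of the limit. Its solutions satisfy $\mathcal Q\le0$ for all $t$, so that $\|z\|^2\le2\|p'\|^2$. The second inequality in \eqref{cone} now gives the second bound in \eqref{dich}.

The lower bounds on the divisors and the inequalities for $\mathsf L$ persist under small changes of $\nu$ and of the $A_j$. This gives the local uniformity.
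\end{proof}

\begin{proof}[Proof of Corollary \ref{floquet}]
For a traveling wave take $t_0=1$ and compose the propagator with the translation to the moving frame. In both cases, \eqref{Duhamel} shows that the monodromy operator is similar to a compact perturbation of a unitary operator. Its spectrum outside the closed unit disc therefore consists of isolated eigenvalues of finite multiplicity.

Let $E$ be the spectral subspace for $|\lambda|>e^{\rho\e^2t_0}$, and $E'$ its spectral complement. By \eqref{dich}, $E\cap E^c=\{0\}$, so $\dim E\le m_\rho$. Applying \eqref{dich} with a slightly larger $\rho$ gives an $m_\rho$-dimensional space that meets $E'$ only at zero. Hence $\dim E=m_\rho$.

For a traveling wave, $E$ and $E'$ are invariant under the whole group. On $E$ the generator has $m_\rho$ eigenvalues with real part above $\rho\e^2$. On $E'$ the growth bound is at most $\rho\e^2$.
\end{proof}

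\section{Linear and Nonlinear Instability}\label{sec6}

\paragraph{Long-wave perturbations.}
\begin{proof}[Proof of Theorem \ref{linear} in cases (i) and (ii)]
The number $\mathsf e_j$ is quadratic in $\nu$, while $\mathsf n_j$ depends only on its direction. If $\mathsf e_j\mathsf n_j<0$ in a direction outside $\mathfrak D$, then $\mathrm{Ind}_j(\nu)>0$ for small $\nu$ in this direction. Theorem \ref{main} and Corollary \ref{floquet} then apply on an open set of $\nu$.

If $d=1$, then $\mathsf e_j<0$, which settles (i). If $d=2$ and $e$ makes an angle $\vartheta$ with $k_j$, then
\[
\nabla^2\omega(k_j)[e,e]=\omega''\cos^2\vartheta+|k_j|^{-1}\omega'\sin^2\vartheta .
\]
This changes sign at a direction $e_*$. By scaling, $\tth|k_j|\notin\mathfrak H$ means that $T(k_j,e_*)\neq0$. So $\mathsf e_j\mathsf n_j<0$ on an open arc of directions on one side of $e_*$. Only finitely many of them lie in $\mathfrak D$.
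\end{proof}

\paragraph{Standing waves in shallow water.}
\begin{proof}[Proof of Theorem \ref{linear} in case (iii)]
By case (i) we may assume that $\tth<\infty$ and $\beta_{\rm St}(\tth)\neq0$. Let $k_1=1$ and $k_2=-1$. The root of \eqref{mustar} satisfies $0<\mu_*<1/2$, because $\omega(2)<2\omega(1)$ and
\[
\omega(\tfrac12)+\omega(\tfrac52)\geq\big(\tfrac12+\sqrt{5/2}\big)\omega(1)>2\omega(1).
\]
Take $c_0<\mu_*$ and $\mu=\mu_*+\e^2\nu$. There is no long mode, so Proposition \ref{triads} applies with $\cC=0$. Let $\cP$ now project on the four coordinates $z_\pm(\mu)$ and $z_\pm(\mu+2)$, and define $\cN$ as in Section \ref{sec5}.

We list the monomials with zero divisor at $\mu=\mu_*$. They lie in entries $(\sigma,\xi)\leftarrow(\sigma',\xi')$ with $\xi,\xi'\in\mu_*+\Z$ and $\xi-\xi'\in\{0,\pm2\}$. Their background frequency is $0$ or $\pm2\omega(1)$.

If $\sigma=\sigma'$, then $|\omega(\xi)-\omega(\xi')|<2\omega(1)$. A zero divisor forces $|\xi|=|\xi'|$, hence $\xi=\xi'$, and the monomial is $|b_a|^2$.

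If $\sigma\ne\sigma'$, then $\omega(\xi)+\omega(\xi')=2\omega(1)$. This excludes $\xi=\xi'$. The function $x\mapsto\omega(1+x)+\omega(1-x)$ decreases strictly on $[0,1]$ and increases strictly afterwards. Hence $\{\xi,\xi'\}=\{\mu_*,\mu_*+2\}$.

So $b_1^2$ couples $z_+(\mu+2)$ with $z_-(\mu)$, and $b_2^2$ couples $z_+(\mu)$ with $z_-(\mu+2)$. These two pairs are disjoint. All other divisors are bounded below, and they grow like $\jb\xi^{1/2}$ on $\cB_2$. We thus reach \eqref{M3} as before.

Let $\beta$ be the coefficient of $b_1^2$ in the entry $(+,\mu_*+2)\leftarrow(-,\mu_*)$ of $\cB_2$. Use \eqref{theta} and remove a scalar rotation. The first block takes the form \eqref{block} with the matrix
\[
-\im\begin{pmatrix}\mathsf e&\beta I_1\\-\bar\beta I_1&-\mathsf e\end{pmatrix},\qquad
\mathsf e=\tfrac12\big(\omega'(\mu_*)+\omega'(\mu_*+2)\big)\nu+\mathsf e_0,
\]
for a real constant $\mathsf e_0$. The second block becomes constant in the same way. Choose $\nu$ with $\mathsf e=0$. The first block then has the eigenvalue $|\beta|I_1$. If $\beta\ne0$, the proofs of Theorem \ref{main} and Corollary \ref{floquet} apply without change, for all $\nu$ near this value.

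Suppose that $\beta=0$. The coefficient $\beta$ does not depend on $S$, and the entries of $\cB_2$ are continuous in $(\mu,\tth)$. Apply Proposition \ref{triads} to the Stokes wave, with $S=\{1\}$, at any exponent $\mu=\mu_*+o(1)$. Subtracting the mean level changes the depth by $O(\e^2)$, and the estimates of Section \ref{sec3} are locally uniform in the depth. The only monomials of $\cB_2(b^S,b^S)$ with small divisors are the one with coefficient $\beta+o(1)$ and its adjoint. They are $o(\e^2)$. After removing the others, the matrix is symmetric up to $o(\e^2)$. So no Bloch eigenvalue has real part of order $\e^2$. This contradicts $\beta_{\rm St}(\tth)\ne0$.
\end{proof}

\paragraph{Subharmonic perturbations of invariant tori.}
\begin{proof}[Proof of Theorem \ref{nonlinear}]
Here $\e$ is fixed and constants may depend on it. Choose $q$ so that $\Lambda/q$ meets the open set of Theorem \ref{linear}. Functions with frequencies in $\Lambda/q$ split into finitely many Bloch spaces, and Proposition \ref{separation} applies on each of them.

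For a perturbation $w=(\hat\eta,\hat\psi)$ at a point of $\cO$, let $|w|$ be the $L^2$ norm of the corresponding variable $z$. Uniformly on $\cO$,
\[
c\|w\|_{H^{-1}}\le|w|\le C\|w\|_{H^1},\qquad |\bar w|\le C|w| .
\]

\emph{Step 1: smooth data with almost maximal growth.} Let $U_\vartheta(t)$ be the propagator along $\mathbf u(\vartheta+\tilde\omega t)$ in the variable $z$. Set
\[
g(t):=\sup_\vartheta\|U_\vartheta(t)\|,\qquad g_L(t):=\sup_\vartheta\|U_\vartheta(t)\Pi_{\le L}\|.
\]
The function $g$ is submultiplicative, so $\lambda:=\lim t^{-1}\log g(t)$ exists. By Theorem \ref{linear}, $\lambda>0$. In particular $g(t)\le Ce^{5\lambda t/4}$. Since $\cM^{\rm off}$ has order $-1/2$, \eqref{Duhamel} gives
\[
g(t)\le1+C\int_0^t\big(g_L(t')+L^{-1/2}g(t')\big)\,\de t' .
\]
Fix $L$ with $CL^{-1/2}<\lambda/2$, and put $\lambda':=9\lambda/10$. By Gronwall's inequality, $e^{-\lambda't}g_L(t)$ is unbounded. Choose $t_n\to\infty$ at which it is at least half its supremum over $[0,t_n]$.

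Pick a phase $\vartheta_n$ and a unit vector in the range of $\Pi_{\le L}$ that almost realize $g_L(t_n)$. Divide the solution by $g_L(t_n)$, return to the variables $(\hat\eta,\hat\psi)$, and take the real or the imaginary part. This gives real solutions $w_n$ of the linearized equations with
\begin{equation}\label{wn}
\|w_n(0)\|_{H^{22}}\to0,\qquad |w_n(t_n)|\geq c,\qquad |w_n(t)|\le Ce^{-\lambda'(t_n-t)}\quad\text{on }[0,t_n].
\end{equation}

\emph{Step 2: nonlinear growth.} Let $\kappa>0$ be small. Put $\delta_1:=\kappa^{3/2}$ and $u_n:=\mathbf u(\vartheta_n)+\kappa w_n(0)$. Suppose that a solution $\tilde u$ starting at $u_n$ stays within $\delta_1$ of $\cO$ in $H^{20}$. Let $u(t):=\mathbf u(\vartheta_n+\tilde\omega t)$ and $w:=\tilde u-u$. Then $w$ is bounded in $H^{20}$.

The map $X:\cH^4\to\cH^1$ is smooth near the compact set $\cO$ \cite{La}. Therefore, when $|w|$ is small,
\begin{equation}\label{taylor}
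|X(u+w)-X(u)-\de X(u)w|\le C\|w\|_{H^4}^2\le C\|w\|_{H^{-1}}^{3/2}\|w\|_{H^{19}}^{1/2}\le C|w|^{3/2}.
\end{equation}
Since $3\lambda'/2>5\lambda/4$, Duhamel's formula and a continuity argument give
\[
|w(t)-\kappa w_n(t)|\le C\kappa^{3/2}e^{-3\lambda'(t_n-t)/2}\quad\text{on }[0,t_n].
\]
For small $\kappa$ it follows that $|w(t_n)|\geq c\kappa$ and $|w(t)|\le C\kappa e^{-\lambda'(t_n-t)}$.

\emph{Step 3: the growth is not along the torus.} By assumption there is an orbit $u'(t)=\mathbf u(\vartheta'+\tilde\omega t)$ with $\|\tilde u(t_n)-u'(t_n)\|_{H^{20}}\le\delta_1$. Let $w':=u'-u$. Since $\mathbf u$ is a $C^1$ embedding, $|w'(t)|$ is comparable to the distance between $\vartheta'$ and $\vartheta_n$, uniformly in $t$. Evaluating at $t_n$, we find $c\kappa\le|w'(t)|\le C\kappa$ for all $t$.

By \eqref{taylor}, both $w$ and $w'$ solve the linearized equations along $u$ with sources $O(\kappa^{3/2})$. At time $t_n$ they differ by $O(\kappa^{3/2})$. Solving backwards for a fixed time $t_1<t_n$, we get
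\[
c\kappa\le|w'(t_n-t_1)|\le C\kappa e^{-\lambda't_1}+C(t_1)\kappa^{3/2}.
\]
This is false if we first choose $t_1$ large and then $\kappa$ small, both independently of $n$. Hence the data $u_n$, for large $n$, have the required property.
\end{proof}

\appendix
\section{The Dirichlet--Neumann operator on Bloch spaces}\label{appA}

We prove \eqref{Y}. Let $\chi$ be smooth on $(-\infty,0]$, with $\chi(0)=1$ and support in $(-\min(1,\tth),0]$. The substitution $y=r+\chi(r)\eta(x)$ maps the fluid to the strip $-\tth<r<0$. It transforms the Dirichlet integral into $\int(1+\mathsf Q)\nabla\phi\cdot\nabla\bar\phi$. Here $\mathsf Q(x,r)$ is a real symmetric matrix that depends analytically on $(\chi'\eta,\chi\nabla\eta)$ and vanishes with them.

Let $\mathsf E\varphi$ be the gradient of the harmonic extension of $\varphi$ to the flat strip, with the Neumann condition at the bottom, or decay in deep water. Then $\mathsf E^*\mathsf E=\Omega^2$. Let $\mathsf R$ be the orthogonal projector on the closure of the gradients of Bloch functions that vanish at $r=0$. Then $\mathsf R\mathsf E=0$.

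The potential with trace $\varphi$ satisfies $\nabla\phi-\mathsf E\varphi\in\operatorname{Ran}\mathsf R$ and $\mathsf R(1+\mathsf Q)\nabla\phi=0$. Hence $\nabla\phi=(1+\mathsf R\mathsf Q)^{-1}\mathsf E\varphi$, and $G(\eta)\varphi=\mathsf E^*(1+\mathsf Q)\nabla\phi$. With $\hat{\mathsf E}:=\mathsf E\Omega^{-1}$, this gives
\begin{equation}\label{series}
G(\eta)=\Omega(1+Y_2)\Omega,\qquad Y_2=\sum_{j\geq0}(-1)^j\,\hat{\mathsf E}^*\mathsf Q(\mathsf R\mathsf Q)^j\hat{\mathsf E}.
\end{equation}

The operators $\hat{\mathsf E}$ and $\mathsf R$ are Fourier multipliers in $x$. Their symbols are operators with values in $L^2((-\tth,0);\mathbb C^{d+1})$, of norm at most one. For $|\xi|\geq1$, their derivatives of order $\alpha$ have norm at most $C_\alpha|\xi|^{-|\alpha|}$. For $\hat{\mathsf E}$ this follows from the profile $\cosh(|\xi|(r+\tth))/\cosh(|\xi|\tth)$, or $e^{|\xi|r}$ in deep water. For $\mathsf R$, write
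\[
\mathsf R(\xi)=\nabla_\xi(\nabla_\xi^*\nabla_\xi)^{-1}\nabla_\xi^*,\qquad\nabla_\xi=(\im\xi,\partial_r).
\]
Each derivative gains a factor $|\xi|^{-1}$, because $\partial_\xi\nabla_\xi$ is bounded and $\nabla_\xi^*\nabla_\xi\geq|\xi|^2$. So all the seminorms $|\cdot|_{0,n}$ of $\hat{\mathsf E}$ and $\mathsf R$ are bounded, uniformly in $\mu$ and locally uniformly in $\tth$.

Multiplication by $\mathsf Q$ has a symbol independent of $\xi$. It is analytic in $\eta$, with $|\mathsf Q|_{0,n}\le C\|\eta\|_{H^{n+d+2}}$ for small $\eta$. The product estimate in \eqref{calc} remains valid for operator-valued symbols. Apply it one factor at a time, multiplying on the right. The $j$-th term of \eqref{series} then has seminorm $|\cdot|_{0,n}$ at most $(C\|\eta\|_{H^{n'+d+2}})^{j+1}$. So the series converges for small $\eta$, and $Y_2\in\Sigma^0$. Each term is self-adjoint.

Taking $\mu=0$, we see that $X$, $B$, $V$ and $a$ are analytic functions of $u$ near zero, with a finite loss of derivatives. In particular $Y_1=a-1\in\Sigma^0$ and $V\cdot\nabla\in\Sigma^1$.

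\end{document}
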